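\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{exmp}[thm]{Example}
\newtheorem{defn}{Definition}[section]
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Os}{O^*}

\title{Truthful Multi-Unit Markets with Subadditive Buyers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the fraction of the optimal welfare that a deterministic truthful mechanism can guarantee, in time polynomial in $n$ and $\log m$, when $m$ identical items are sold to $n$ subadditive buyers. The answer is $3/4$: any larger constant requires $m^{\Omega(1)}$ bits of communication, even with two buyers. More generally, the threshold is $(1+1/c)/2$ for subadditive valuations within a factor $c$ of XOS. When valuations are given as explicit lists of bids, we show that no deterministic truthful fully polynomial approximation scheme exists unless $\mathrm{P}=\mathrm{NP}$. Both lower bounds match VCG-based mechanisms, and neither places any structural assumption on the mechanism.
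\end{abstract}

\section{Introduction}

A seller has $m$ identical items. Buyer $i\in[n]$ has value $v_i(q)$ for $q$ of them, and the seller wants quantities $q_1,\dots,q_n$ with $\sum_i q_i\le m$ that maximize the welfare $\sum_i v_i(q_i)$. The supply is large, so an efficient procedure is one that runs in time polynomial in $n$ and $\log m$.

Computation and incentives are each easy to handle alone. The problem has a fully polynomial approximation scheme (FPTAS), and the VCG mechanism finds the optimum truthfully. What can be done under both constraints is a basic question of algorithmic mechanism design, and Nisan's survey of the field \cite{Nisan15} is built around it.

Ezra, Feldman, Roughgarden and Suksompong \cite{EFRS17} study the simplest truthful method, posted prices, across the hierarchy of complement-free valuations. For subadditive buyers, the hardest class in this hierarchy, they show that a uniform price guarantees $1/3$ of the optimum when valuations are known, and that static item prices cannot guarantee more than $1/2$. Every deterministic truthful mechanism is a pricing scheme in a wider sense: each buyer chooses from a menu of quantities whose prices depend on the other buyers' reports. This paper finds the limit of all such schemes for subadditive buyers.

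The best known mechanisms are due to Dobzinski and Nisan \cite{DN10}. They are \emph{maximal in range}: they optimize exactly over a fixed set of allocations and charge VCG payments. They guarantee $3/4-\epsilon$ for subadditive valuations accessed by queries, and $1-\epsilon$, in time exponential in $1/\epsilon$, for explicit bids. Dobzinski and Nisan asked whether other truthful mechanisms can do better. They later found truthful multi-unit auctions outside the VCG family with ratios arbitrarily close to $1$ \cite{DN15}, so the question cannot be answered by showing that VCG is the only option. We show that both of their guarantees are nevertheless optimal.

\subsection{The Model}

A mechanism maps reported valuations to quantities and payments. It is deterministic, has no prior information, and may leave items unsold. In the \emph{query model} it asks the buyers about their valuations. Our positive result uses value queries, and our negative result allows arbitrary communication. In the model of \emph{explicit bids}, each valuation is a step function given by the list of its steps (an XOR bid).

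\begin{exmp}\label{ex}
Two buyers value every nonempty bundle at $1$, except that the first has value $2$ for $a$ or more items and the second has value $2$ for $m-a$ or more. Both are subadditive. The allocation $(a,m-a)$ has welfare $4$, and every other allocation has welfare at most $3$.
\end{exmp}

A maximal-in-range mechanism that beats $3/4$ must therefore optimize over all of these allocations, which is expensive \cite{NS06}. The example does not by itself constrain other mechanisms, since binary search finds $a$ quickly.

\subsection{Our Results}

\begin{table}[h]
\centering
\begin{tabular}{|l|c|c|}
\hline
 & Achievable & Not achievable\\ \hline
Submodular, queries & $1$ \cite{Vickrey61} & \\ \hline
XOS, queries & $1-\epsilon$ (\ref{upper}) & \\ \hline
Subadditive and $c$-close to XOS, queries & $\frac{1+1/c}{2}-\epsilon$ (\ref{upper}) & $\frac{1+1/c}{2}+\epsilon$ (\ref{main})\\ \hline
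Subadditive, queries & $\frac34$ (\ref{upper}) & $\frac34+\epsilon$ (\ref{main})\\ \hline
Subadditive, explicit bids & PTAS \cite{DN10} & FPTAS, unless P $=$ NP (\ref{bids})\\ \hline
\end{tabular}
\caption{Efficient deterministic truthful mechanisms. Parentheses point to statements in this paper. The last column is our contribution; Proposition~\ref{upper} is a small variant of \cite{DN10}.}
\end{table}

Our main result, Theorem~\ref{main}, is that beating $3/4$ by a constant requires $m^{\Omega(1)}$ communication, which is exponential in $\log m$. Ezra et al.\ show that every symmetric subadditive valuation is within a factor $2$ of an XOS valuation, and the theorem gives the exact threshold for every factor $c\in(1,2]$. In particular, the truthful approximation scheme for XOS buyers is lost for every $c>1$.

Characterizations in the style of Roberts' theorem \cite{Roberts79} examine ties among three allocations and rely on the buyers' choices fitting together at such a tie. Subadditive buyers keep much of their value when their choices do not fit, so a guarantee near $3/4$ does not provide this. Our proof instead uses a single binary decision on which the two buyers must agree. The mechanism could make this decision cheap to compute by penalizing allocations that require a precise division of the items. We show that if the penalty grows with the size of the values, then the two buyers see different penalties and together demand more than $m$ items. The penalty is thus negligible for large values, where the decision solves set disjointness.

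Our second result, Theorem~\ref{bids}, rules out a truthful FPTAS even for subadditive buyers with four bids each. By contrast, single-minded buyers admit one \cite{BKV05}. Under the Exponential Time Hypothesis (ETH), the exponent $O(1/\epsilon)$ in the running time of the scheme of \cite{DN10} is also optimal. The proof shows that a truthful mechanism with ratio $1-1/(30n)$ reveals the optimum of a weighted welfare problem far more precisely than its ratio promises.

\subsection{Further Related Work}

Earlier lower bounds for truthful approximation in multi-unit auctions restrict the mechanism. Lavi, Mu'alem and Nisan \cite{LMN03} treat two buyers and require all items to be allocated. Dobzinski and Nisan treat VCG-based mechanisms in both of our models \cite{DN10}, and \emph{scalable} mechanisms, whose allocation does not depend on the unit of money \cite{DN15}. These bounds are proved for valuations with complements. We borrow two ideas from this work: comparing outcomes through differences of values \cite{Roberts79,LMN03}, and studying a mechanism through its restrictions to valuations with few steps, with the approximation guarantee used to exclude outcomes \cite{DN15}. Our final encoding of set disjointness follows Nisan and Segal \cite{NS06}.

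Our main theorem cannot extend to randomized mechanisms. There is an FPTAS that is truthful in expectation \cite{DD09} and an approximation scheme that is universally truthful \cite{Vocking12}.

For distinct items, Assadi et al.\ \cite{AKSW20} separate the communication complexity of truthful mechanisms from that of algorithms. The lower bounds of \cite{DRV22,Qiu26} require truthful play to be a dominant strategy of the protocol itself. We require only that the function computed by the protocol be truthful, so our bound covers that stronger notion too.

\section{Preliminaries}

A \emph{valuation} is a nondecreasing function $v:\{0,\dots,m\}\to\mathbb{R}_{\ge0}$ with $v(0)=0$. We use the following classes, as in \cite{EFRS17}.

\begin{defn}
A valuation $v$ is \emph{subadditive} if $v(q+q')\le v(q)+v(q')$ whenever $q+q'\le m$. It is \emph{XOS} if $v(q)/q$ is nonincreasing for $q\ge1$. It is \emph{$c$-close to XOS} if $v/c\le\tilde v\le v$ for some XOS valuation $\tilde v$.
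\end{defn}

Let $\V_c$ be the class of subadditive valuations that are $c$-close to XOS. Then $\V_1$ is the class of XOS valuations, and $\V_2$ is the class of all subadditive valuations \cite[Section~3]{EFRS17}.

A mechanism is \emph{truthful} if no buyer can increase value minus payment by misreporting, whatever the others report. Its \emph{ratio} is the fraction of the optimal welfare $\OPT$ that it guarantees on every input. We use two standard consequences of truthfulness. First, once the other reports are fixed, a buyer faces a \emph{menu} of prices $p(q)\in\mathbb{R}\cup\{\infty\}$ and receives a quantity maximizing $v(q)-p(q)$. Second, if she receives $q$ when reporting $v$ and $q'$ when reporting $v'$, then adding the two optimality conditions gives \emph{weak monotonicity}:
\begin{equation}\label{wmon}
(v'-v)(q')\ \ge\ (v'-v)(q).
\end{equation}
We also use the fact that deciding whether two privately held subsets of $[p]$ intersect requires $\Omega(p)$ bits of communication \cite{KN97}.

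\section{Valuations given by queries}

\subsection{Upper bound}

\begin{prop}\label{upper}
For $0<\epsilon<1$ there is a truthful mechanism that uses $\mathrm{poly}(n,\log m,1/\epsilon)$ time and value queries and has ratio at least $(1+1/c)/2-\epsilon$ on $\V_c$. For $\epsilon=1/2$ its ratio on subadditive valuations is at least $3/4$.
\end{prop}

\begin{proof}
Consider the allocations obtained as follows. Choose a buyer and a power of two $b\le m$. Give the other buyers multiples of $b$, totalling at most $3n^2b/\epsilon$ items, and give the chosen buyer the rest. Dynamic programming optimizes over this range, and VCG payments make the result truthful.

Let $q_1\ge q_2\ge\cdots$ be an optimal allocation of all $m$ items, and let $b$ be the largest power of two not exceeding $\max(1,\epsilon q_2/n)$. Then $q_2<2nb/\epsilon$. If $b=1$, the optimum is in the range. Otherwise $nb\le\epsilon q_2$. Round $q_3,q_4,\dots$ up to multiples of $b$. Then either round $q_2$ up, or replace it by $(\lfloor q_2/b\rfloor-n+2)b$, and give buyer 1 the rest. Both allocations are in the range. In the first only buyer 1 loses items, in the second only buyer 2 does, and the loser keeps at least a $1-\epsilon$ fraction of her items.

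One of these two buyers contributes at most $\OPT/2$. She keeps at least a $(1-\epsilon)/c$ fraction of her value. For $\epsilon=1/2$ she keeps at least half of it by subadditivity.
\end{proof}

\subsection{Lower bound}

The next theorem shows that Proposition~\ref{upper} is tight. It extends to more buyers by adding buyers with zero valuations.

\begin{thm}\label{main}
For every $1<c\le2$ and $\delta>0$ there is $\gamma>0$ such that the following holds for all large $m$. Every truthful mechanism for two buyers with valuations in $\V_c$ and ratio at least $(1+1/c)/2+\delta$ needs $m^\gamma$ bits of communication to compute its allocation. This holds even if all values are integers no larger than $m$.
\end{thm}

Fix such a mechanism, and call the buyers Alice and Bob. Put
\[
\beta=\frac1{c-1}\ge1,\qquad \Lambda=2\beta+3,\qquad\text{so that}\qquad \frac{1+1/c}{2}=\frac{2\beta+1}{2\beta+2}.
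\]
For the rest of this section, $\epsilon>0$ is sufficiently small in terms of $c$ and $\delta$, and $C=\lceil100\Lambda/\epsilon^2\rceil$. The constant in $O(\epsilon)$ depends only on $c$. Other implicit constants may also depend on $\epsilon$.

\paragraph{A family with two outcomes.}
Let $h=\lceil m/2\rceil$ and $K=\lfloor m/4\rfloor-1$. For $k\in[K]$, Alice is \emph{at position $k$} if she receives $k+1$ items, and Bob is at position $k$ if he receives $m-1-k$ items. Thus Alice can be at $i$ and Bob at $j$ exactly when $i\le j$.

A \emph{frame} is a pair $(s,\rho)$ of nonnegative integers, and its \emph{base} is $t=\lceil\beta(1+\epsilon)\max(s,\rho)\rceil$. Alice's valuation is specified by a frame and a nonincreasing \emph{regret} function $r:[K]\to\mathbb{Z}_{\ge0}\cup\{\infty\}$:
\[
v(q)=\begin{cases}
t+s+\rho & \text{if } q\ge h,\\
t+s+\rho-r(\min(q-1,K)) & \text{if } 2\le q<h \text{ and this regret is finite},\\
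t & \text{for all other } q\ge1.
\end{cases}
\]
Bob's valuation is specified by his own frame, with base $t'$, and a nonincreasing \emph{gain} function $y:[K]\to\mathbb{Z}_{\ge0}$:
\[
w(q)=\begin{cases}
t'+y(\max(m-1-q,1)) & \text{if } q\ge m-1-K,\\
t' & \text{for all other } q\ge1.
\end{cases}
\]
Such a pair is \emph{admissible} if some position has both finite regret and positive gain, and for some $\sigma\ge C$:
\begin{itemize}
\item all positive gains and the first coordinates of both frames lie in $[\sigma,(1+\epsilon)\sigma]$;
\item all finite regrets and the second coordinates of both frames lie in an interval of length $\epsilon\sigma$.
\end{itemize}
The pair is \emph{narrow} if these two conditions hold with $\epsilon/2$ in place of $\epsilon$.

The outcome is a \emph{split} if Alice is at a position of finite regret and Bob is at a position of positive gain. We say that \emph{Alice wins} if she receives at least $h$ items and Bob receives at least one. In that case Bob's value is $t'$.

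\begin{lem}\label{two}
In an admissible pair both valuations belong to $\V_c$, and either the outcome is a split or Alice wins. If Alice's frame is $(s,\rho)$, then the outcome is a split when $\rho\le\epsilon s$, and Alice wins when $\rho\ge\Lambda s$.
\end{lem}

\begin{proof}
Bob's nonzero values lie in $[t',ct']$ and $c\le2$, so $w\in\V_c$. Alice's values for $1\le q<h$ lie in $[t,ct]$, and $v(m)-v(K+1)=r(K)\le(c-1)t$. If $q+q'\ge h$, then one of $q,q'$ is at least $K+1$. These facts give subadditivity. They also give $v/c\le\tilde v\le v$ for the XOS valuation defined by $\tilde v(q)=\max\{t,\ v(K+1)\min(1,q/h)\}$ for $q\ge1$.

Let $u=\max(s,\rho)$. The following estimates hold up to $O(\epsilon)u$. Both bases equal $\beta u$. A split has welfare $2\beta u+2s$, and a win for Alice has welfare $2\beta u+s+\rho$. Both are feasible, so $\OPT\ge2\beta u+s+u$.

In any other outcome, either Alice has at least $h$ items and Bob has none, or Alice has fewer than $h$ and one buyer's value is at most the base. The welfare is then at most $2\beta u+s$, where the first case uses $\rho\le\beta u$. Since
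\[
\frac{2\beta u+s}{2\beta u+s+u}\le\frac{2\beta+1}{2\beta+2},
\]
the ratio excludes these outcomes when $\epsilon$ is small. If $\rho\le\epsilon s$, the same estimate excludes a win for Alice. If $\rho\ge\Lambda s$, a split achieves a fraction at most
\[
\frac{2\beta\Lambda+2}{(2\beta+1)\Lambda+1}+O(\epsilon)=\frac{2\beta+1}{2\beta+2}+O(\epsilon),
\]
so it is excluded.
\end{proof}

By \eqref{wmon} and Lemma~\ref{two}, among admissible pairs a split remains a split if Alice changes her report so that her regret at her current position strictly decreases. The same holds if Bob's gain at his current position strictly increases. The buyer may change frames at the same time.

\paragraph{Thresholds.}
Alice is \emph{simple from $i$ with regret $r_0$} if her regret is $r_0$ at positions $k\ge i$ and infinite elsewhere. Bob is \emph{simple up to $j$ with gain $y_0$} if his gain is $y_0$ at positions $k\le j$ and zero elsewhere. For an interval $I=[i,j]$ of positions, let $\langle I,y_0,r_0\rangle$ be this pair, with both frames equal to $(y_0,r_0)$. For integers $y\ge C$ define
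\[
F_I(y)=\max\{r_0:\ \langle I',y_0,r_0\rangle\text{ splits for some interval } I'\subseteq I\text{ and some } C\le y_0\le y\}.
\]
By definition $F_I(y)$ is nondecreasing in $y$ and under inclusion of intervals. Lemma~\ref{two} gives
\begin{equation}\label{growth}
\lfloor\epsilon y\rfloor\le F_I(y)\le\Lambda y .
\end{equation}
Up to additive constants, these thresholds determine whether a narrow pair splits.

\begin{lem}\label{thresh}
Consider a narrow pair whose positive gains are at least $2C$. Let $i\le j$ range over positions with $r(i)<\infty$ and $y(j)>0$.
\begin{enumerate}
\item[(a)] If the pair splits, then $r(i)\le F_{[i,j]}(y(j)+2)+2$ for some $i\le j$.
\item[(b)] If $r(i)\le F_{[i,j]}(y(j)-C)-C$ for some $i\le j$, then the pair splits.
\end{enumerate}
\end{lem}

\begin{proof}
We start with an observation. Suppose that a pair splits in which Alice is simple from $i$ with regret $r_0$ and Bob is simple up to $j$ with gain $y_0$. Suppose that a second pair has $r(i)<r_0$ and $y(j)>y_0$, and that the numbers in the two pairs jointly satisfy the two conditions for admissibility. Then the second pair splits. To see this, change Alice's report and then Bob's. Alice is at a position $\ge i$ when she changes, so her regret there decreases. Bob is at a position $\le j$ when he changes, so his gain there increases.

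(a) Let Alice be at $i$. We may assume $r(i)\ge2$. Make her simple from $i$ with regret $r(i)-1$. The outcome is still a split, with Bob at some $j\ge i$. Make him simple up to $j$ with gain $y(j)+1$. The outcome is again a split, and by the observation $\langle[i,j],y(j)+2,r(i)-2\rangle$ splits.

(b) Let $\langle I',y_0,r_0\rangle$ attain $F_{[i,j]}(y(j)-C)$. Then $y_0\le y(j)-C$ and $r_0\ge r(i)+C$. Moreover $\lfloor\epsilon(y(j)-C)\rfloor\le r_0\le\Lambda y_0$, so both $y(j)$ and $r_0$ are at most $2\Lambda y_0/\epsilon$. Walk from $(y_0,r_0)$ to $(y(j),r(i))$ in $C$ nearly equal integer steps. Each step strictly raises the gain and strictly lowers the regret, in both cases by at most $\epsilon y_0/10$. Apply the observation at each step, using the pairs $\langle I',\cdot,\cdot\rangle$ at the intermediate points and the given narrow pair at the end.
\end{proof}

\paragraph{Choosing the positions.}
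For $I\subset W$, the difference $F_W-F_I$ is the penalty imposed when the items must be divided within $I$ rather than anywhere in $W$. We first find many disjoint intervals whose penalty is small for small gains. Set
\begin{gather*}
a=\lceil200/\epsilon\rceil,\qquad a'=\lceil(\Lambda a+2)/\epsilon\rceil,\qquad T=\lceil4\Lambda a'^3\rceil+1,\\
N=\lfloor K^{1/(4T)}\rfloor,\qquad d_0=\lfloor\sqrt N\rfloor,\qquad e_0=\lfloor d_0/(2a')\rfloor .
\end{gather*}
We only use gains up to $2N$, so all values in the proof are integers of size $O(N)\le m$.

\begin{lem}\label{select}
There are intervals $W'\subset W$ with the same right endpoint, a partition of $W\setminus W'$ into $N$ intervals called \emph{blocks}, and an integer $z_0\in[ad_0,a'd_0]$, such that $F_W=F_{W'}$ on $[C,2N]$ and
\[
F_I(z_0+d_0)\ge F_W(z_0)+e_0\qquad\text{for every block } I.
\]
\end{lem}

\begin{proof}
Let $Y=\{ad_0,(a+1)d_0,\dots,a'd_0\}$ and $\Phi(I)=\sum_{y\in Y}F_I(y)$. By \eqref{growth}, $0\le\Phi(I)\le(T-1)e_0$. Start with an interval $U$ of $N^{4T}$ positions and cut it into $N^4$ equal parts. If some part $I$ has $\Phi(I)<\Phi(U)-e_0$, replace $U$ by $I$ and repeat. There are at most $T-1$ replacements. We end with an interval $U$ whose $N^4$ parts all satisfy $F_I(y)\ge F_U(y)-e_0$ for every $y\in Y$.

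For $0\le\ell<N^3$, let $W_\ell$ be $U$ without its first $\ell N$ parts. The integer $\sum_{y=C}^{2N}F_{W_\ell}(y)$ is nonincreasing in $\ell$ and lies in $[0,4\Lambda N^2]$. It is therefore equal for two consecutive intervals $W\supset W'$, and then $F_W=F_{W'}$ term by term. The blocks are the parts in $W\setminus W'$.

By \eqref{growth}, $F_W(a'd_0)-F_W(ad_0)\ge d_0$. Hence two consecutive points $z_0,z_0+d_0$ of $Y$ satisfy $F_W(z_0+d_0)\ge F_W(z_0)+2e_0$. The claim follows because $F_I\ge F_U-e_0\ge F_W-e_0$ on $Y$.
\end{proof}

Write $F=F_W$, and let $C_1=\lceil1000\Lambda(C+2)/\epsilon\rceil$ and $C_2=2C+6$. Call an integer $z$ \emph{calm} if $F(z+C+2)\le F(z)+C_1$. For $d_0\le Z\le N$, telescoping and \eqref{growth} give $\sum_{z=C}^{Z}(F(z+C+2)-F(z))\le2(C+2)\Lambda Z$. Consequently,
\begin{equation}\label{calm}
\text{at most $\epsilon Z/500$ integers in $[C,Z]$ are not calm.}
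\end{equation}

\paragraph{The penalty cannot grow.}
The next lemma is the main step. It carries the inequality of Lemma~\ref{select} to larger gains at a constant additive cost.

\begin{lem}\label{step}
Let $I$ be a block. Let $d_0\le z<z'\le N$, $d\ge0$ and $e>C_1+C_2$ be integers such that $z'$ is calm and $z'-z$, $d$ and $e$ are at most $\epsilon z/100$. Then
\[
F_I(z+d)\ge F(z)+e\quad\Longrightarrow\quad F_I(z'+d+C_2)\ge F(z')+e-C_2 .
\]
\end{lem}

\begin{proof}
Suppose that the first inequality holds and the second fails. Write $I=[i,j]$ and $W'=[i',j']$, so that $j<i'$. Define two valuations.
\begin{itemize}
\item Alice's valuation $v$ has frame $\varphi=(z'+C+4,F(z))$. Her regret is infinite before $i$, is $F(z)+e-C$ on $[i,i')$, and is $F(z)+3$ from $i'$ on.
\item Bob's valuation $w$ has frame $\psi=(z',F(z'))$. His gain is $z'+d+C_2-2$ up to $j$, is $z'+C$ on $(j,j']$, and is zero afterwards.
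\end{itemize}
We bound the menus induced by $v$ and $w$ using four test pairs, all of which are narrow when $m$ is large. We then show that the mechanism has no valid outcome on $(v,w)$.

\emph{Bob's menu against $v$.} Both tests use the frame $\varphi$ for Bob.
\begin{enumerate}
\item If Bob is simple up to $j$ with gain $z+d+C$, the pair splits by Lemma~\ref{thresh}(b) applied to $I$. Let $q_1$ be his quantity, which is at a position $\le j$.
\item If Bob is simple up to $j'$ with gain $z-2$, Alice wins by Lemma~\ref{thresh}(a). Indeed, all relevant intervals lie in $W$, and all regrets exceed $F(z)+2$. Let $q_0$ be his quantity.
\end{enumerate}
Measure his prices and utilities relative to those of $q_0$. By the first test, $q_1$ costs at most $z+d+C$. By the second, every position in $(j,j']$ costs at least $z-2$, and every nonempty bundle smaller than these costs at least $0$. Under $w$, the utility of $q_1$ is therefore at least $z'-z+C+4$. The positions in $(j,j']$ give at most $z'-z+C+2$, and smaller nonempty bundles give at most $0$. So on $(v,w)$ Bob receives either nothing or at least $m-1-j$ items.

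\emph{Alice's menu $p$ against $w$.} Both tests use the frame $\psi$ for Alice.
\begin{enumerate}
\setcounter{enumi}{2}
\item If Alice is simple from $i'$ with regret $F(z')-C$, the pair splits by Lemma~\ref{thresh}(b) applied to $W'$, since $F_{W'}=F$. Let $q_2$ be her quantity, which is at a position $\ge i'$.
\item If Alice is simple from $i$ with regret $F(z')+e-C_2+2$, she wins by Lemma~\ref{thresh}(a). For intervals inside $I$, the bound in that lemma is at most $F_I(z'+d+C_2)+2$, which is below her regret by assumption. For intervals ending in $(j,j']$, it is at most $F(z'+C+2)+2\le F(z')+C_1+2$, which is also below her regret. Let $q_3$ be her quantity.
\end{enumerate}
The third test gives $p(q_3)-p(q_2)\ge F(z')-C$. For a quantity $q$ at a position in $[i,i')$, the fourth gives $p(q_3)-p(q)\le F(z')+e-C_2+2$. Hence
\[
p(q_2)-p(q)\le e-C-4<e-C-3=v(q_2)-v(q).
\]
For $1\le q\le i$, the third test gives
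\[
p(q_2)-p(q)\le z'+C<z'+C+1=v(q_2)-v(q).
\]
So on $(v,w)$ Alice receives either nothing or at least $i'+1$ items.

\emph{The contradiction.} Since $(i'+1)+(m-1-j)>m$, one buyer receives nothing. The pair $(v,w)$ need not be admissible, but both valuations lie in $\V_c$, so the ratio applies. Put $u=\max(z,F(z))$ and $u'=\max(z,F(z'))$. Up to factors $1+O(\epsilon)$, the two bases are $\beta u$ and $\beta u'$, and $z\le u\le u'\le\Lambda z$.

If Bob receives nothing, the welfare is at most $v(m)\le(\beta+2)u\le(2\beta+1)u$, while $\OPT\ge v(m)+\beta u'\ge v(m)+u$. If Alice receives nothing, the welfare is at most $w(m)\le(\beta\Lambda+1)z=(2\beta+1)(\beta+1)z$, while placing both buyers at $i$ shows that $\OPT\ge w(m)+(\beta+1)z$. In both cases the mechanism achieves a fraction at most $\frac{2\beta+1}{2\beta+2}+O(\epsilon)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
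Let $x\in[N/2,N]$ be calm. By \eqref{calm}, we can move from $z_0$ to $x$ through calm integers so that each step multiplies the current point by at most $1+\epsilon/100$, and each step but the last by at least $1+\epsilon/200$. There are $O(\log N)$ steps. Start from Lemma~\ref{select} and apply Lemma~\ref{step} at each step. Throughout, $d\le2d_0\le\epsilon z_0/100$ and $e_0/2\le e\le e_0$, so its hypotheses hold. We obtain
\begin{equation}\label{top}
F_I(x+2d_0)\ge F(x)+e_0/2\qquad\text{for every block } I.
\end{equation}

By \eqref{calm}, the interval $[N/2,N]$ contains $\Omega(\sqrt N)$ calm integers that are pairwise at least $3d_0$ apart. A constant number of squares of side $\epsilon N/100$ cover $[N/2,N]\times[0,\Lambda N]$. We can therefore choose such integers $x_0>x_1>\dots>x_{p+1}$, with $p=\Theta(\sqrt N)$, so that all points $(x_\ell,F(x_\ell))$ lie in one square. Put
\[
r_\ell=F(x_\ell)+3,\qquad y_\ell=x_\ell+2d_0+C .
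\]
By \eqref{top} and the spacing of the points,
\begin{equation}\label{code}
r_\ell\le F_I(y_\ell-C)-C\ \text{ for every block } I,\qquad r_\ell>F(y_{\ell'}+2)+2\ \text{ for } \ell<\ell'.
\end{equation}

Let $I_1,\dots,I_p$ be the first $p$ blocks from the left, and suppose that Alice and Bob hold sets $A,B\subseteq[p]$. Both use the frame $(x_0,F(x_0))$. On $I_\ell$, Alice's regret is $r_\ell$ if $\ell\in A$ and $r_{\ell-1}$ otherwise. It is infinite before $I_1$ and keeps its last value after $I_p$. On $I_\ell$, Bob's gain is $y_\ell$ if $\ell\in B$ and $y_{\ell+1}$ otherwise. It takes its first value before $I_1$ and is zero after $I_p$. Both functions are nonincreasing, and the pair is narrow.

If $\ell\in A\cap B$, the pair splits by \eqref{code} and Lemma~\ref{thresh}(b). If $A\cap B=\emptyset$, then for all positions $i\le j$ in these blocks, the index of the regret at $i$ is smaller than the index of the gain at $j$. Alice then wins by \eqref{code} and Lemma~\ref{thresh}(a). The allocation thus decides disjointness on $[p]$, and computing it takes $\Omega(\sqrt N)=m^{\Omega(1)}$ bits.
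\end{proof}

\section{Explicit bids}

For explicit bids of total length $\ell$, the mechanism of \cite{DN10} has ratio $1-\epsilon$ and runs in time $\ell^{O(1/\epsilon)}$. We show that this dependence on $\epsilon$ is necessary.

\begin{thm}\label{bids}
Unless $\mathrm{P}=\mathrm{NP}$, there is no truthful FPTAS for subadditive valuations with at most four steps each. Under ETH, no truthful approximation scheme for explicit subadditive bids runs in time $O_\epsilon(\ell^{\,o(1/\epsilon)})$.
\end{thm}

The notation in this section is independent of the previous one. Fix $n\ge3$, $M\ge n$, and a truthful mechanism with ratio $1-1/(30n)$ for $m=(n+1)M+n$ items. We write $\Os$ for bounds that hide a fixed polynomial in $n$, independent of $M$ and of the mechanism.

\subsection{Balanced profiles}

A \emph{bid} is a nondecreasing integer function $u$ on $\{0,\dots,M\}$ with $u(0)=0$. It stands for the valuation
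\[
v(q)=u(M)+u(\lfloor q/(n+1)\rfloor)\qquad(q\ge1),
\]
which is subadditive because its nonzero values are within a factor $2$ of each other. Call $\lfloor q/(n+1)\rfloor$ the buyer's \emph{share}. Shares always sum to at most $M$, and any such shares can be realized while giving every buyer an item.

Fix an integer \emph{scale} $s\ge n^{c_0}$, where $c_0$ is a large absolute constant, and let $s^+=(1+\frac1{2n})s$. Buyer $i$ is \emph{passive} if $u_i(M)\le s^+$. A profile is \emph{balanced} if:
\begin{itemize}
\item every positive $u_i(k)$ with $k<M$ lies in $[s,s^+]$, and $u_i(M)\le(2n+1)s$ for all $i$;
\item all but at most three buyers are passive;
\item some feasible shares $k_1,\dots,k_n$ have $u_i(k_i)>0$ for all $i$.
\end{itemize}
A profile \emph{splits} if the mechanism's shares have $u_i(k_i)>0$ for all $i$. Buyer $i$ \emph{wins} if her share is $M$.

\begin{lem}\label{bal}
In a balanced profile every buyer receives an item, and either the profile splits or a buyer who is not passive wins. If some $u_i(M)\ge2ns$, the profile does not split.
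\end{lem}

\begin{proof}
We have $\OPT\le(n+1)s+4(2n+1)s\le11ns$, so the mechanism loses less than $s/2$. Leaving a buyer without an item loses at least $s$. If the profile does not split and no non-passive buyer wins, then $\sum_iu_i(k_i)\le(n-1)s^+\le ns-s/2$, while $ns$ is attainable. Finally, a split has $\sum_iu_i(k_i)\le ns^+<2ns-s$.
\end{proof}

Since every buyer receives an item, the terms $u(M)$ cancel in \eqref{wmon}. Among balanced profiles, \eqref{wmon} therefore holds for bids and shares.

Let $L=\lfloor s/(20n)\rfloor$, and fix positive integer \emph{demands} $a=(a_1,\dots,a_n)$ with sum at most $M$. The \emph{simple bid} $(x_i,r_i)$ is zero below $a_i$, is $x_i$ on $[a_i,M-1]$, and is $x_i+r_i$ at $M$. Here $x_i\in[s,s+4L]$, and $r_i\ge0$ is the \emph{premium}.

When all other premiums are zero, let $P_i(x)$ be the largest premium with which the profile splits for some choice of $x_i$. It depends only on $x_{-i}$. Lemma~\ref{bal} gives $L\le P_i\le(2n-1)s$. With the other premiums zero, \eqref{wmon} shows that the profile splits for every $x_i$ if $r_i<P_i(x)$, while $i$ wins if $r_i>P_i(x)$. Raising the value $x_j$ of a buyer with zero premium preserves a split, so $P_i$ is nondecreasing. In the next subsection at most three premiums are nonzero and none exceeds $(2n-1)s+L$, so all profiles are balanced.

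\subsection{The thresholds are weighted welfare}

\begin{lem}\label{lines}
For every pair $i\ne j$ and every choice of the remaining coordinates of $x$, there are slopes $\lambda_{ij}=1/\lambda_{ji}\in[1/\Gamma,\Gamma]$, where $\Gamma=60n^2$, with the following property. Changing $x_j$ by $\Delta$ within $[s+1,s+4L-1]$ changes $P_i$ by $\lambda_{ij}\Delta\pm\Os(\sqrt s)$, and likewise with $i$ and $j$ exchanged.
\end{lem}

\begin{proof}
Give the other buyers zero premiums. Write $x,y$ for $x_i,x_j$, write $F(y),G(x)$ for $P_i,P_j$, and list only the bids of $i$ and $j$. We claim that $i$ wins in
\[
\mathsf{A}(x,y)=\big((x+1,F(y)+1),\ (y-1,G(x)-1)\big).
\]
A split would survive changing $j$'s bid to $(y,0)$, contrary to the definition of $F$. Also, the profile splits if $i$ bids $(x,0)$, so by \eqref{wmon} her share is not zero and $j$ does not win. Symmetrically, $j$ wins in
\[
\mathsf{B}(x,y)=\big((x-1,F(y)-1),\ (y+1,G(x)+1)\big).
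\]
Next, for $p,q\ge3$ and arguments in the stated interval,
\begin{equation}\label{exch}
F(y+q)-F(y)-p\ \text{ and }\ G(x+p)-G(x)-q\ \text{ are neither both $\ge5$ nor both $\le-5$.}
\end{equation}
If both are at least $5$, combine $i$'s bid from $\mathsf{B}(x,y+q)$ with $j$'s bid from $\mathsf{A}(x+p,y)$. Compared with the profile in which she won, each buyer's bid has risen at share $M$ and nowhere else. By \eqref{wmon} both win, which is impossible. If both are at most $-5$, combine $i$'s bid from $\mathsf{A}(x,y+q)$ with $j$'s bid from $\mathsf{B}(x+p,y)$. Compared with the profile in which she lost, each buyer's positive values have all fallen. Both then receive shares on which their bids are zero, contrary to Lemma~\ref{bal}.

Let $R=20n^2$. Each of $F$ and $G$ increases by at most $2ns\le R(4L-2)$ in total. So for each $p\le4L-2$, each increases by at most $2Rp$ on some interval of length $p$. Let $k=\lfloor\sqrt s\rfloor$ and $b=\min_y(F(y+k)-F(y))\le2Rk$. Applying \eqref{exch} with $(p,q)=(b+5,k)$ and a minimizing $y$ gives
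\[
G(x+b+5)-G(x)\ge k-4\qquad\text{for all } x.
\]
In particular $b\ge k/(3R)\ge8$. Applying \eqref{exch} with $(b-5,k)$ and with $(b+5,k-9)$ now gives
\[
G(x+b-5)-G(x)\le k+4,\qquad F(y+k-9)-F(y)\le b+9\qquad\text{for all } x,y.
\]
By monotonicity, the increase of $F$ on an interval of length $\Delta$ lies between $\lfloor\Delta/k\rfloor b$ and $\lceil\Delta/(k-9)\rceil(b+9)$. That of $G$ lies between $\lfloor\Delta/(b+5)\rfloor(k-4)$ and $\lceil\Delta/(b-5)\rceil(k+4)$. Take $\lambda_{ij}=b/k$.
\end{proof}

The slope $\lambda_{ij}$ might still depend on the bid of a third buyer. The next lemma lets us rule this out. Let $J=[s+L,s+2L]$.

\begin{lem}\label{cycle}
For $x\in J^n$ and distinct $i,j,l$, we have $\lambda_{ij}\lambda_{jl}\lambda_{li}=1\pm\Os(s^{-1/2})$.
\end{lem}

\begin{proof}
Define the \emph{excess} of buyer $i$ as $e_i=r_i-P_i(x)$. If a profile splits, it still splits after each $j\neq i$ in turn changes to $(x_j+1,0)$. Hence $r_i\le P_i(x+\mathbf 1)$ for every $i$. If a profile does not split, repeatedly choose an unchanged buyer $j$ who is not the current winner and change her bid to $(x_j-1,0)$. By \eqref{wmon} the profile still does not split. When one unchanged buyer $i$ remains, we get $r_i\ge P_i(x-\mathbf 1)$.

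By Lemma~\ref{lines}, there is thus an $\eta=\Os(\sqrt s)$, at least as large as the error in that lemma, such that the following holds for $x\in[s+2,s+4L-2]^n$. The profile splits if all excesses are below $-\eta$, and it does not split if some excess is above $\eta$. Let $g=\lceil2\Gamma\eta\rceil+2$.

Suppose that $x\in J^n$, that a buyer $j$ wins, and that $t=\max_{i\ne j}\lambda_{ji}e_i$ lies in $[0,L]$. We claim that
\begin{equation}\label{winner}
e_j\ge t-2g-2 .
\end{equation}
If $j$ bids $(x_j+\lfloor t\rfloor+g,\ P_j-g)$, all excesses are below $-\eta$ and the profile splits. If she bids $(x_j+\lfloor t\rfloor-g,\ P_j-g-1)$, the maximizing buyer has excess above $\eta$ and the profile does not split. The second bid has a smaller premium than the first, so by \eqref{wmon} it does not win, and her share is $0$. Her original bid wins, so its value at $M$ is at least that of the second bid. This gives \eqref{winner}.

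Now fix distinct $i,j,l$. Give the other buyers zero premiums, and set
\[
e_l=\lfloor L/\Gamma^3\rfloor,\qquad e_j=\lfloor\lambda_{jl}e_l\rfloor-2g-3,\qquad e_i=\lfloor\lambda_{ij}e_j\rfloor-2g-3 .
\]
All three lie in $(\eta,L/\Gamma]$, so one of these buyers wins and \eqref{winner} applies. It excludes $i$ and $j$. Hence $l$ wins, and $e_l\ge\lambda_{li}\lambda_{ij}\lambda_{jl}e_l-\Os(\sqrt s)$. This bounds the product from above. Reversing the cycle bounds its reciprocal.
\end{proof}

To compare different demands we use the following \emph{raising step}. Suppose that a profile of simple bids splits, and that only buyer $i$ may have a nonzero premium. Let $u$ be a balanced profile with $u_j(1)>0$ and $u_j(a_j)>x_j$ for all $j$, with $u_i(M)=x_i+r_i$, and with all $j\ne i$ passive. Then $u$ splits. Indeed, replace the bids one at a time. The changing buyer's bid rises at her current share. It is unchanged at $0$, and for buyer $i$ also at $M$. By \eqref{wmon} and Lemma~\ref{bal} her new share is neither $0$ nor $M$, so the profile still splits.

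\begin{lem}\label{weights}
For every scale $N\ge n^{c_0}$ there are weights $\alpha_i\ge1/(n\Gamma^2)$ summing to $1$ such that, at scale $N$, for all demands $a$, all $x\in J^n$ and all $i$,
\[
x_i+P_i(x)=\frac{\alpha\cdot x}{\alpha_i}\pm\Os(\sqrt N).
\]
\end{lem}

\begin{proof}
First fix $a$ and any scale $s$. The slope $\lambda_{ij}$ does not depend on $x_i$ or $x_j$. For any other $l$, Lemma~\ref{cycle} gives $\lambda_{ij}=\lambda_{il}\lambda_{lj}\pm\Os(s^{-1/2})$, and this product does not depend on $x_l$. So every slope is constant on $J^n$ up to $\Os(s^{-1/2})$. Take $\alpha$ proportional to $(1,\lambda_{12},\dots,\lambda_{1n})$ at one point of $J^n$. Then $\lambda_{ij}=\alpha_j/\alpha_i\pm\Os(s^{-1/2})$, and Lemma~\ref{lines} gives constants $\kappa_i(s)$ with
\begin{equation}\label{affine}
x_i+P_i(x)=\kappa_i(s)+\frac{\alpha\cdot x}{\alpha_i}\pm\Os(\sqrt s)\qquad(x\in J^n).
\end{equation}

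Next compare the scales $s$ and $s'=s-\lfloor L/2\rfloor$. Both intervals $J$ contain $[s+L,s+5L/4]$. For $z$ in this overlap, the two versions of $P_i(z,\dots,z)$ differ by at most $1$, since they are thresholds for the same profiles. Evaluating \eqref{affine} near the two ends of the overlap and extrapolating to $z=0$ gives $|\kappa_i(s)-\kappa_i(s')|=\Os(\sqrt s)$. Descend in this way from $N$ to a scale in $[n^{c_0},2n^{c_0}]$, where $|\kappa_i|=\Os(1)$. The scales shrink by a factor $1-\Omega(1/n)$ at each step, so $|\kappa_i(N)|=\Os(\sqrt N)$.

It remains to show that the weights $\alpha^a$ at scale $N$ barely depend on $a$. Let $z=N+L$ and $x=(z,\dots,z)$. With demands $a$, the profile in which only $i$ has a premium, equal to $P_i(x)-1$, splits. By the raising step, so does the profile with demands $\mathbf 1$, values $z+1$, and the same $u_i(M)$. Hence
\[
z/\alpha^a_i\le z/\alpha_i^{\mathbf 1}+\Os(\sqrt N),
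\]
and so $\alpha^{\mathbf 1}_i-\alpha^a_i\le\Os(N^{-1/2})$ for every $i$. Both vectors sum to $1$, so they agree up to $\Os(N^{-1/2})$. Take $\alpha=\alpha^{\mathbf 1}$.
\end{proof}

\subsection{The reduction}

Work at scale $N$ and let $B=N+L+1$. A profile is \emph{flat for $i$} if $u_j(k)\in[B,B+L-2]$ for all $j$ and $1\le k<M$, if $u_j(M)=u_j(M-1)$ for $j\ne i$, and if $u_i(M)\le2nN$. Its \emph{weighted optimum} is
\[
W=\max\Big\{\sum_j\alpha_ju_j(k_j):\ k_j\ge1,\ \sum_jk_j\le M\Big\}.
\]

\begin{lem}\label{flat}
There is $E=\Os(\sqrt N)$ such that, in every profile that is flat for $i$, buyer $i$ wins if $u_i(M)>W/\alpha_i+E$ and does not win if $u_i(M)<W/\alpha_i-E$.
\end{lem}

\begin{proof}
Suppose that $u_i(M)<W/\alpha_i-E$, and let the shares $a$ attain $W$. Take simple bids with demands $a$ and values $x_j=u_j(a_j)-1$, where only $i$ has a premium and $x_i+r_i=u_i(M)$. They split by Lemma~\ref{weights}, so $u$ splits by the raising step.

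Now suppose that $u_i(M)>W/\alpha_i+E$ and that $u$ splits. Process the buyers in turn. If $j$ currently has share $a_j$, replace her bid by the simple bid with demand $a_j$ and value $x_j=u_j(a_j)+1$. Its premium is zero, except that buyer $i$ keeps her value at $M$; this is possible because $W/\alpha_i\ge u_i(a_i)$. The bid rises at $a_j$, does not rise below $a_j$, and for $i$ does not rise at $M$. The profile therefore remains balanced and still splits. At the end every share is at least the corresponding demand, so $\sum_ja_j\le M$. Lemma~\ref{weights} gives $u_i(M)\le x_i+P_i(x)\le W/\alpha_i+\Os(\sqrt N)$, a contradiction for a suitable $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{bids}]
By Lemma~\ref{bal}, buyer $i$ does not win a flat profile with $u_i(M)=u_i(M-1)$, and she wins with $u_i(M)=2nN$. Binary search finds two consecutive values at which she does not win and wins, respectively. By Lemma~\ref{flat}, this determines $W/\alpha_i$ up to $E+1$ using $O(\log N)$ runs of the mechanism. When all bids equal $B$ on $[1,M-1]$ we have $W=B$, so we can compute numbers $\theta_i=1/\alpha_i\pm\Os(N^{-1/2})$. We can then compute $W$ up to $\Os(\sqrt N)$ for any flat profile.

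Take a \textsc{Subset Sum} instance with $t$ positive integers and target $T\ge1$, and divide the integers evenly into $n$ groups. Set
\[
M=T+n,\qquad N=(n^{c_1}T)^4,\qquad D=N^{3/4},
\]
where $c_1$ is a large absolute constant. For $1\le k<M$, let $g_j(k)$ be the largest subset sum of group $j$ that is at most $\min(k-1,T)$, and let
\[
u_j(k)=B+\lfloor D\theta_jg_j(k)\rfloor .
\]
These values lie in $[B,B+L-2]$. If $T^*$ is the largest subset sum of the instance not exceeding $T$, then $W=B+DT^*\pm\Os(\sqrt N)$. The total error is below $D/2$, so we can recover $T^*$.

With $n=t\ge3$, every valuation in the proof has at most four steps, and an FPTAS run with $\epsilon=1/(30n)$ solves \textsc{Subset Sum} in polynomial time. With $n$ constant, the bids have length $2^{t/n}\mathrm{poly}(t,\log T)$. A running time $O_\epsilon(\ell^{\,o(1/\epsilon)})$ would then solve \textsc{Subset Sum} in time $2^{\gamma t}\mathrm{poly}(t,\log T)$ for every fixed $\gamma>0$. The standard reduction from 3-SAT produces a number of integers linear in the number of variables and clauses. Under ETH, 3-SAT cannot be solved in time subexponential in that number \cite{IPZ01}.
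\end{proof}

\section{Discussion}

For subadditive buyers, maximal-in-range mechanisms achieve the best ratio available to efficient deterministic truthful mechanisms. In the query model the threshold falls from $1$ to $3/4$ as the distance from XOS grows from $1$ to $2$. For explicit bids, ratio $1-\epsilon$ costs a running-time exponent of order $1/\epsilon$ under ETH.

The exponent $\gamma$ in Theorem~\ref{main} tends to zero with $\delta$. We do not know whether this is necessary, that is, whether for every $\gamma>0$ some truthful mechanism beats $3/4$ by a constant using $m^\gamma$ queries. It would also be interesting to know whether the feasibility argument of Lemma~\ref{step} has a counterpart for submodular buyers and distinct items, where the sharp jumps in value that we use are not available.

\end{document}
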